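\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[P\'olya's bisection problem in high dimensions]{P\'olya's bisection problem and extremal domains for Sobolev-Poincar\'e inequalities in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in all sufficiently high dimensions, the ball is harder to bisect than any other open set of the same volume. This solves, in these dimensions, a problem of P\'olya that had been settled for convex sets in the plane. We also prove the convex body isoperimetric conjecture at every fixed volume fraction in all sufficiently high dimensions. It follows that the ball has the best constant in a family of Sobolev-Poincar\'e inequalities.
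\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be the open unit ball of $\R^n$, let $\omega_n$ be its volume, and let $\mu=dx/\omega_n$. For an open set $\Omega$ with $\mu(\Omega)=1$, the isoperimetric profile $I_\Omega(v)$ is the least area, divided by $\omega_n$, that is needed inside $\Omega$ to enclose a set of measure $v$. For the ball one has (cf. \cite[p. 163]{Maz})
\begin{equation}
I_B(v)\geq\frac{\omega_{n-1}}{\omega_n}\,(2v)^{1-1/n},\qquad 0<v\leq\tfrac12, \label{mazya}
\end{equation}
with equality at $v=\frac12$. Mart\'in and Milman \cite{MM} transfer lower bounds of this kind into Sobolev-Poincar\'e inequalities with constants independent of the dimension, and the ball is one of their models. For convex bodies, dimension free lower bounds are now supplied by the solution of the Kannan-Lov\'asz-Simonovits conjecture \cite{BKL}, and a criterion for Gaussian isoperimetric type follows from the preprint \cite{OAI}. These results, which we shall not use, hold up to absolute factors.

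Here we ask how much there is to transfer: which domain has the largest profile, and hence the best inequalities? The \emph{convex body isoperimetric conjecture} (cf. \cite{Berry}) predicts that, for convex $\Omega$ with $\mu(\Omega)=1$,
\begin{equation}
I_\Omega(v)\leq I_B(v). \label{conj}
\end{equation}
The case $v=\frac12$ is the problem of the ``longest shortest fence'', which goes back to P\'olya \cite{Pol} (cf. \cite[A26]{CFG}). It is the $L^1$ counterpart of the Szeg\H{o}-Weinberger inequality \cite{Wei}. It was solved for $n=2$ by Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT}, and partial planar results for other $v$ can be found in \cite{Berry}, \cite{WW}. As far as we know, (\ref{conj}) has not been proved for general convex bodies in any dimension $n\geq3$, for any value of $v$.

We shall show that, for $n$ larger than an absolute constant, \emph{every} open set with $\mu(\Omega)=1$ satisfies
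\begin{equation}
\int_{S^{n-1}}\sup_{t\in\R}\cH^{n-1}\left(\Omega\cap\{x\cdot\theta=t\}\right)d\sigma(\theta)\leq\omega_{n-1}, \label{maxsec}
\end{equation}
where $\sigma$ is the uniform probability on the sphere. In particular some hyperplane bisects $\Omega$ with area at most $\omega_{n-1}$, and (\ref{conj}) holds for $v=\frac12$ without convexity.\footnote{Some restriction on $n$ is needed in (\ref{maxsec}). An equilateral triangle of area $\pi$ has a chord longer than $2.3$ in every direction. In the plane even the shortest bisecting chord is not maximized by the disc (cf. \cite{EFKNT}).} For convex sets we prove (\ref{conj}) for all $v\in[\varepsilon,1-\varepsilon]$ as soon as $n\geq n_0(\varepsilon)$. In both results equality holds only for balls, and there is a remainder term. We have not computed the thresholds. The low dimensions, and volumes tending to zero in a fixed dimension, remain open.

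To explain the method, suppose first that $\Omega=-\Omega$. Then all hyperplanes through the origin bisect $\Omega$, and the problem is solved by the classical formula
\[
\int\cH^{n-1}(\Omega\cap\theta^{\perp})\,d\sigma(\theta)=\frac{n-1}{n}\,\omega_{n-1}\int_\Omega\frac{d\mu}{|x|}\leq\omega_{n-1}.
\]
This inequality holds with a margin proportional to a certain distance $D$ from $\Omega$ to $B$. For general $\Omega$ each hyperplane has to be moved, and the increase in area is, a priori, also of order $D$. We choose the origin so as to cancel the spherical harmonics of degree one, as Weinberger did. We then show that all the remaining harmonics together cost only $O(D^{3/2}+D/n)$. This settles the problem when $D$ is below an absolute constant. To reach that range we prove that most marginals of an arbitrary set of measure one are close to mixtures of translates of one Gaussian.

Two ideas are borrowed. Hypercontractivity was used by Klartag and Regev \cite{KR} to show that the spherical Radon transform is strongly smoothing in high dimensions, and the study of typical marginals through independent samples goes back to Sudakov and to Diaconis and Freedman (cf. \cite{DF}). With a non-sharp constant, (\ref{maxsec}) follows for $n\geq3$ from the work of Oberlin and Stein \cite{OS}; see also \cite{Fal}, and \cite{Gu} for the width-volume inequality.

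Section \ref{back} contains the estimates on spherical harmonics and marginals. The main theorems are stated and proved in Section \ref{main}. In Section \ref{appl} we apply them to Sobolev-Poincar\'e inequalities, to the integral transference condition of \cite{MM}, and to the Radon transform.

\section{Background\label{back}}

Throughout, $n$ exceeds a suitable absolute constant and $\Omega\subset\R^n$ is open with $\mu(\Omega)=1$. The letters $c,C$ denote positive constants independent of $n$ and $\Omega$. We write $x=r\xi$ with $r=|x|$, so that $d\mu=nr^{n-1}dr\,d\sigma(\xi)$.

\subsection{Isoperimetry}

Let $P(E;\Omega)$ be the De Giorgi perimeter of $E$ in $\Omega$, divided by $\omega_n$. The \textbf{isoperimetric profile} and the \textbf{asymmetry} of $\Omega$ are
\[
I_\Omega(v)=\inf\{P(E;\Omega):\mu(E\cap\Omega)=v\},\qquad \cA(\Omega)=\inf_{x}\mu(\Omega\triangle(B+x)).
\]
Clearly $I_\Omega(v)=I_\Omega(1-v)$. For $0<v\leq\frac12$, the infimum $I_B(v)$ is attained by a set
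\begin{equation}
\{x\in B:2\,x\cdot\theta>s(1+|x|^2)\},\qquad 0\leq s<1, \label{cap}
\end{equation}
that is, by a half ball or by a cap orthogonal to $\partial B$ (cf. \cite{BoS}, \cite{Ros}).

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and let $\cI=\varphi\circ\Phi^{-1}$. Then $\cI''=-1/\cI\leq-2$. We have
\begin{equation}
\sqrt n\,\cI(v)\leq I_B(v)\leq I_B(\tfrac12)=\frac{\omega_{n-1}}{\omega_n}\leq\sqrt n. \label{gauss}
\end{equation}
For the first inequality, note that $\mu|_B$ is the image of the uniform probability on $S^{n+1}$ under an orthogonal projection, and that the profile of $S^{n+1}$ is at least $\sqrt n\,\cI$ (cf. \cite{BL}). The second follows by using half spaces as competitors.

\subsection{Spherical harmonics}

Let $\varrho(z)=c_n(1-z^2/n)_+^{(n-3)/2}$ be the density of $\sqrt n\,\xi\cdot\theta$ under $\sigma$. Then $\varrho\to\varphi$ locally uniformly as $n\to\infty$, and
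\begin{equation}
|\varrho^{(i)}(z)|\leq C(1+|z|)^i(1-z^2/n)_+^{(n-3)/2-i},\qquad 0\leq i\leq4. \label{rho}
\end{equation}
Let $Q_0=1$, $Q_1=z$, $Q_2,\dots$ be the orthonormal polynomials for $\varrho$, and put $w_k=Q_k\varrho$. The spherical harmonics of degree $k$ form a space of dimension $d_k\geq(n-1)_k/k!$, where $(a)_k=a(a+1)\cdots(a+k-1)$. Its reproducing kernel is $\sqrt{d_k}\,Q_k(\sqrt n\,\xi\cdot\theta)$.

For $u\in L^2(\sigma)$, let $A_zu(\theta)$ be the mean of $u$ over the parallel $\{\xi:\sqrt n\,\xi\cdot\theta=z\}$. The Funk-Hecke formula gives, in $L^2(d\sigma(\theta))$,
\begin{equation}
\varrho(z)A_zu(\theta)=\sum_{k\geq0}w_k(z)\int u(\xi)\,Q_k(\sqrt n\,\xi\cdot\theta)\,d\sigma(\xi). \label{funk}
\end{equation}
The Gegenbauer equations for $Q_k$ and $Q_k'$ have eigenvalues $k(k+n-2)/n$ and $(k-1)(k+n-1)/n$, both at most $k^2$. Hence $\int(Q_k^{(j)})^2(1-z^2/n)^j\varrho\leq(k+1)^{2j}$ for $j\leq2$. By (\ref{rho}), $|\varrho^{(i)}|^2\leq C(1-z^2/n)^2\varrho$ for $i\leq2$. Leibniz's rule now yields
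\begin{equation}
\|w_k\|_{H^2(\R)}\leq C(k+1)^2. \label{wk}
\end{equation}

Lieb's sharp Hardy-Littlewood-Sobolev inequality, in the form given by Beckner \cite{Be}, implies that a spherical harmonic $Y$ of degree $k$ satisfies
\[
\|Y\|_q^2\leq\frac{(n-1-a)_k}{(a)_k}\|Y\|_2^2,\qquad 2\leq q<\infty,\quad a=\frac{n-1}{q}.
\]
By Minkowski's inequality in $L^{q/2}$, the same holds when $Y$ takes values in a Hilbert space. If $k\geq2$ and $a\geq9$, the constant is at most
\[
d_k\frac{k!}{(a)_k}\leq\frac{2d_k}{a^2}\prod_{j=3}^k\frac{j}{j+8}\leq\frac{Cd_k}{a^2k^8}.
\]
Thus
\begin{equation}
d_k^{-1/2}\|Y\|_q\leq Ck^{-4}\,\frac qn\,\|Y\|_2,\qquad k\geq2,\quad 2\leq q\leq\frac n{10}. \label{hyper}
\end{equation}

\subsection{Marginals}

For a Borel set $U$ with $\mu(U)\leq1$, let
\[
F_{U,\theta}(y)=\mu\{x\in U:\sqrt n\,x\cdot\theta\leq y\},\qquad f_{U,\theta}=F_{U,\theta}'.
\]
When $U=\Omega$ we write $F_\theta$ and $f_\theta$. Comparison with a ball centered at $x$ gives
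\begin{equation}
\int_U|x-x'|^{-i}\,d\mu(x')\leq\frac{n}{n-i}\,\mu(U)^{1-i/n},\qquad 1\leq i\leq5. \label{riesz}
\end{equation}

\begin{lemma}\label{smooth}
For $j=0,1,2$,
\[
\int\|f_{U,\theta}^{(j)}\|_{2}^2\,d\sigma(\theta)=|\varrho^{(2j)}(0)|\int_U\int_U\frac{d\mu(x)\,d\mu(x')}{|x-x'|^{2j+1}}\leq C\mu(U)^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $K(y)=\int_U\int_U|x-x'|^{-1}\varrho(y/|x-x'|)\,d\mu\,d\mu$. This is the density of $\sqrt n\,(x-x')\cdot\theta$, so its Fourier transform is $\int|\widehat{f}_{U,\theta}|^2d\sigma\geq0$. By (\ref{rho}) and (\ref{riesz}), $K\in C^4$. Hence, by Fourier inversion and Plancherel's theorem, the left hand side equals $(-1)^jK^{(2j)}(0)$. The inequality follows from (\ref{riesz}).
\end{proof}

Thus $f_{U,\theta}\in H^2(\R)\subset C^1(\R)$ for almost every $\theta$, and we always use the continuous representative. For such $\theta$,
\begin{equation}
\cH^{n-1}\left(\Omega\cap\{\sqrt n\,x\cdot\theta=y\}\right)\leq\sqrt n\,\omega_nf_\theta(y)\qquad\text{for every }y. \label{lsc}
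\end{equation}
Indeed, equality holds for almost every $y$, and the left hand side is lower semicontinuous because $\Omega$ is open.

\subsection{Deviation from the ball}

We say that $\Omega$ is \textbf{centered} if $\int_\Omega\xi\,d\mu=0$. Put
\[
g=\chi_\Omega-\chi_B,\qquad \delta(r)=\min\{|r-1|,1\},\qquad D=D(\Omega)=\int|g|\,\delta(r)\,d\mu\leq2,
\]
and let $R=\{\frac12<r<2\}$. The part of $\Omega\triangle B$ outside $R$ has measure at most $2D$.

\begin{lemma}\label{bath}
Let $Y\geq0$ be a function on $S^{n-1}$ with $\|Y\|_q\leq q/n$ for $2\leq q\leq n/10$. Then
\[
\int_R|g|\,Y(\xi)\,d\mu\leq C\big(D+\sqrt{D/n}\,\big).
\]
\end{lemma}

\begin{proof}
Let $\lambda\geq\lambda_0=3e^{40}$ and $t(y)=\int(Y-\lambda y/n)_+\,d\sigma$. With $y=n|r-1|$ we have $r^{n-1}\leq e^y$, so
\[
\int_R|g|\,Y\,d\mu\leq\lambda D+2\int_0^nt(y)e^y\,dy.
\]
Since $(Y-a)_+\leq Y^qa^{1-q}$, we have $t(y)\leq\frac qn\big(\frac{q}{\lambda y}\big)^{q-1}$. Also $t(y)\leq2/n$. For $y\leq1$ we take $q=3$ and obtain $t(y)\leq\frac Cn\min\{1,(\lambda y)^{-2}\}$. For $1\leq y\leq n$ we take $q=2+y/20\leq3y$ and obtain $t(y)\leq\frac{9y}{n\lambda}e^{-2y}$. The last integral is therefore at most $C/(n\lambda)$. If $D>0$, choose $\lambda=\lambda_0+(nD)^{-1/2}$. If $D=0$, there is nothing to prove.
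\end{proof}

Taking $Y=1/n$ when $nD\leq1$, and using $\cA(\Omega)\leq2$ otherwise, we get
\begin{equation}
\cA(\Omega)^2\leq CnD. \label{asym}
\end{equation}
The next estimate is the key to both theorems. Its point is that the square of the right hand side is much smaller than $D$ when $D$ is small and $n$ is large.

\begin{lemma}\label{key}
Let $\Omega$ be centered and let $\mathsf H$ be a separable Hilbert space. Let $\alpha_k:[\frac12,2]\to\mathsf H$ be measurable, with $\|\alpha_k(r)\|\leq K(k+1)^2$, and suppose that $\alpha_0,\alpha_1$ are $K$-Lipschitz. Put
\[
Z_k(\theta)=\int_Rg(x)\,Q_k(\sqrt n\,\xi\cdot\theta)\,\alpha_k(r)\,d\mu(x).
\]
Then $\sum_{k\geq0}\|Z_k\|_{L^2(\sigma;\mathsf H)}\leq CK\big(D+\sqrt{D/n}\,\big)$.
\end{lemma}

\begin{proof}
Let $k\leq1$. Since $\int g\,d\mu=0$ and $\int g\,\xi\,d\mu=0$, we may integrate over $\R^n$ with $\alpha_k(r)$ replaced by $\chi_R\,\alpha_k(r)-\alpha_k(1)$. This vector has norm at most $CK\delta(r)$, so Minkowski's inequality gives $\|Z_k\|\leq CKD$.

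Let $k\geq2$. Then $Z_k$ is an $\mathsf H$-valued spherical harmonic of degree $k$. If $Y$ is another one, with $\|Y\|_2=1$, then
\[
\int\langle Z_k,Y\rangle\,d\sigma=d_k^{-1/2}\int_Rg\,\langle\alpha_k(r),Y(\xi)\rangle\,d\mu\leq CKk^{-2}\big(D+\sqrt{D/n}\,\big),
\]
by (\ref{hyper}) and Lemma \ref{bath}. Take the supremum over $Y$ and sum over $k$.
\end{proof}

\section{The main theorems\label{main}}

\begin{theorem}\label{thm1}
There are absolute constants $n_0$ and $c>0$ such that, for $n\geq n_0$ and every open $\Omega\subset\R^n$ with $|\Omega|=|B|$,
\[
\int_{S^{n-1}}\sup_{t\in\R}\cH^{n-1}\left(\Omega\cap\{x\cdot\theta=t\}\right)d\sigma(\theta)\leq\omega_{n-1}\Big(1-\frac cn\,\cA(\Omega)^2\Big).
\]
In particular, $I_\Omega(\frac12)\leq I_B(\frac12)\big(1-\frac cn\cA(\Omega)^2\big)$.
\end{theorem}

\begin{theorem}\label{thm2}
For each $\varepsilon\in(0,\frac12]$ there are $n_0(\varepsilon)$ and $c(\varepsilon)>0$ such that, for $n\geq n_0(\varepsilon)$ and every open convex $\Omega\subset\R^n$ with $|\Omega|=|B|$,
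\[
I_\Omega(v)\leq I_B(v)\Big(1-\frac{c(\varepsilon)}{n}\,\cA(\Omega)^2\Big),\qquad\varepsilon\leq v\leq1-\varepsilon.
\]
\end{theorem}

We first treat sets with small $D$. Notice that $D$ can be small while $\Omega\cap B$ is empty, so this is a weak assumption.

\begin{proposition}\label{loc1}
There are absolute constants $D_0,c>0$ such that, if $n$ is large and $\Omega$ is centered with $D\leq D_0$, then
\[
\int\max_yf_\theta(y)\,d\sigma(\theta)\leq\frac{\omega_{n-1}}{\sqrt n\,\omega_n}-cD.
\]
\end{proposition}

\begin{proof}
The marginal of the ball is $f_B(y)=\frac{\omega_{n-1}}{\sqrt n\,\omega_n}(1-y^2/n)_+^{(n-1)/2}$. Let $\Xi(\theta)=\|f_\theta-f_B\|_{H^2(\R)}$ and $g_r(\xi)=g(r\xi)$. The contribution of $R$ to $f_\theta(y)-f_B(y)$ is
\[
\int_{1/2}^2r^{-1}\varrho(y/r)\,A_{y/r}g_r(\theta)\,nr^{n-1}dr.
\]
By (\ref{funk}) it equals $\sum Z_k$, with $\mathsf H=H^2(\R)$ and $\alpha_k(r)=r^{-1}w_k(\cdot/r)$. The hypotheses of Lemma \ref{key} follow from (\ref{wk}) and (\ref{rho}). The sets $(\Omega\setminus B)\setminus R$ and $(B\setminus\Omega)\setminus R$ have measure at most $2D$, and to them we apply Lemma \ref{smooth}. Altogether,
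\begin{equation}
\int\Xi^2\,d\sigma\leq C\big(\sqrt D+1/n\big)D. \label{xi1}
\end{equation}
Put $m=\min\{|y|,1\}$. Since $f_B(y)\leq f_B(0)-cm^2$ and $H^2(\R)$ embeds in $C^1$,
\[
f_\theta(y)-f_\theta(0)\leq-cm^2+Cm\,\Xi(\theta)\leq C\,\Xi(\theta)^2\qquad\text{for all }y.
\]
Next, $\int f_\theta(y)\,d\sigma=\int_\Omega r^{-1}\varrho(y/r)\,d\mu$ for almost every $y$, and hence, by continuity, for $y=0$. As $\int g\,d\mu=0$,
\[
\int f_\theta(0)\,d\sigma-f_B(0)=\varrho(0)\int g\,\Big(\frac1r-1\Big)d\mu\leq-\frac{\varrho(0)}{2}D.
\]
For $D_0$ small and $n$ large, this gain absorbs the loss estimated in (\ref{xi1}).
\end{proof}

\begin{proposition}\label{loc2}
For each $\varepsilon\in(0,\frac12]$ there are $n_1$ and $D_0,c>0$ such that, if $n\geq n_1$ and $\Omega$ is convex and centered with $D\leq D_0$, then
\[
I_\Omega(v)\leq I_B(v)-c\sqrt n\,D,\qquad\varepsilon\leq v\leq\tfrac12.
\]
\end{proposition}

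\begin{proof}
In this proof constants may depend on $\varepsilon$. We may assume $D>0$.

\emph{The competitors.} Let $\psi(r)=(1+r^2)/(2r)$ for $r\leq1$ and $\psi(r)=1$ for $r\geq1$. The optimal set (\ref{cap}) is $B\cap\{\sqrt n\,\xi\cdot\theta>z_0\psi(r)\}$, where $z_0=s\sqrt n$. Since $\psi\geq1$, Chebyshev's inequality gives $z_0\leq\varepsilon^{-1/2}$. Fix a smooth $\eta$ supported in $(\frac12,2)$, with $0\leq\eta\leq1$ and $\eta=1$ near $1$. For $|\tau|\leq1$ put
\[
h(r,\tau)=z_0\psi(r)+\tau\eta(r),\qquad E(\theta,\tau)=\{r\xi:\sqrt n\,\xi\cdot\theta>h(r,\tau)\}.
\]
Let $V(\theta,\tau)=\mu(E(\theta,\tau)\cap\Omega)$ and $p(\theta,\tau)=n^{-1/2}P(E(\theta,\tau);\Omega)$. The area formula for a hypersurface of revolution gives
\begin{equation}
p(\theta,\tau)=\int b\,\varrho(h)\,A_h[\chi_\Omega(r\,\cdot)](\theta)\,nr^{n-1}dr,\qquad b=\Big(\frac{1-h^2/n}{r^2}+\frac{(\partial_rh)^2}{n}\Big)^{1/2}, \label{area}
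\end{equation}
where $b\,\varrho(h)$ is read as $0$ if $|h|\geq\sqrt n$.

Denote by $V_B(\tau)$ and $p_B(\tau)$ the same quantities for the ball. Then $V_B(0)=v$ and $p_B(0)=I_B(v)/\sqrt n\leq1$. All dependence on $\tau$ comes from $R$, where $h$ is bounded. Hence, for large $n$,
\[
V_B'\leq-c_0<0,\qquad |V_B''|+|p_B'|+|p_B''|\leq C.
\]
Put $\Lambda=p_B'(0)/V_B'(0)$, so that $|\Lambda|\leq C$, and
\[
L=p-\Lambda(V-v),\qquad L_B=p_B-\Lambda(V_B-v).
\]
Then $L_B(0)=p_B(0)$ and $|L_B(\tau)-L_B(0)|\leq C\tau^2$.

\emph{The average gain.} Let $W_k(z)=\int_z^\infty w_k$, so that $|W_k|\leq1$. Let $\ell(r)$ be the value of $b\,\varrho(h)-\Lambda W_0(h)$ at $\tau=0$. By (\ref{area}),
\[
\int L(\theta,0)\,d\sigma-p_B(0)=\int g\,(\ell(r)-\ell(1))\,d\mu.
\]
Put $\beta=(1-z_0^2/n)^{1/2}\varrho(z_0)\geq c$. For $r\geq1$ we have $\ell(1)-\ell(r)=\beta(1-1/r)\geq\beta\delta(r)/2$. On $[\frac12,1]$ we have $|\ell''|\leq C$, and $\ell'(1)=-\beta$ because $\psi'(1)=0$. Moreover $\ell\geq-|\Lambda|$ everywhere. So there is $r_1=r_1(\varepsilon)<1$ such that
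\[
\ell(r)-\ell(1)\geq\tfrac\beta2(1-r)-C\chi_{\{r<r_1\}},\qquad0<r\leq1.
\]
Since $\int_{r_1}^1(1-r)nr^{n-1}dr\geq\frac1{n+1}-r_1^n$, it follows for large $n$ that
\[
\int_u^1(\ell(r)-\ell(1))\,nr^{n-1}dr\geq\frac\beta4\int_u^1(1-r)\,nr^{n-1}dr,\qquad0\leq u\leq1.
\]
A centered open convex set contains the origin. Therefore $B\setminus\Omega$ meets each ray in a (possibly empty) interval $u\leq r<1$. This is the only use of convexity. We conclude that
\begin{equation}
\int L(\theta,0)\,d\sigma\leq p_B(0)-\tfrac\beta4D. \label{gain}
\end{equation}

\emph{The fluctuations.} By (\ref{funk}) and (\ref{area}), the contributions of $R$ to $V-V_B$ and to $p-p_B$ have the form $\sum Z_k$, with $\mathsf H=H^2(-1,1)$ and, respectively,
\[
\alpha_k(r)=W_k(h(r,\cdot)),\qquad\alpha_k(r)=b(r,\cdot)\,w_k(h(r,\cdot)).
\]
The function $h$ is affine in $\tau$ with slope in $[0,1]$, so (\ref{wk}) gives $\|\alpha_k(r)\|\leq C(k+1)^2$. The Lipschitz condition for $k\leq1$ follows from (\ref{rho}), because $\psi'$ is Lipschitz on $[\frac12,2]$. Thus Lemma \ref{key} applies.

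For almost every $\theta$, the function $p(\theta,\cdot)$ therefore agrees with a $C^1$ function at all rational $\tau$. By Fatou's lemma $p(\theta,\cdot)$ is lower semicontinuous, so it is bounded above by that function. From now on $p$ denotes this $C^1$ majorant; (\ref{gain}) is unaffected. The function $V(\theta,\cdot)$ is continuous and needs no modification.

The contributions of $\R^n\setminus R$ do not depend on $\tau$, and the one to $V-V_B$ is at most $2D$ in absolute value. Hence
\[
\Xi(\theta)=\sup_{|\tau|\leq1}\big(|V-V_B|+|\partial_\tau(L-L_B)|\big)
\]
satisfies
\begin{equation}
\int\Xi^2\,d\sigma\leq C(D+1/n)D. \label{xi2}
\end{equation}

\emph{Correction of the volume.} If $\Xi(\theta)\leq c_0$, the intermediate value theorem gives $\tau$ with $|\tau|\leq\Xi(\theta)/c_0$ and $V(\theta,\tau)=v$. For this $\tau$,
\[
n^{-1/2}I_\Omega(v)\leq p(\theta,\tau)=L(\theta,\tau)\leq L(\theta,0)+C\tau^2+|\tau|\,\Xi(\theta)\leq L(\theta,0)+C\,\Xi(\theta)^2.
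\]
If $\Xi(\theta)>c_0$, then $p_B(0)\leq L(\theta,0)+C\,\Xi(\theta)^2$, because $L\geq-|\Lambda|$. Integrating, and using (\ref{gain}) and (\ref{xi2}), we obtain for $D_0$ small and $n$ large
\[
\min\{n^{-1/2}I_\Omega(v),\,p_B(0)\}\leq p_B(0)-\tfrac\beta8D.
\]
Since $D>0$, the minimum is the first term.
\end{proof}

We now show that a counterexample in high dimensions would have small $D$. Let $\mathcal M$ be the convex, translation invariant set of distribution functions $\Phi*\pi$, where $\pi$ is a probability measure on $\R$. Distances to $\mathcal M$ are taken in the uniform norm.

\begin{lemma}\label{mix}
Uniformly over Borel sets $U$ that lie in a ball of radius $n$ and satisfy $1/n\leq\mu(U)\leq1$,
\[
\int\operatorname{dist}\big(F_{U,\theta}/\mu(U),\,\mathcal M\big)\,d\sigma(\theta)\to0\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
We may assume that $U\subset nB$. Let $N=\lfloor\sqrt n\rfloor$, and let $X_1,\dots,X_N$ be independent and uniform in $U$. Fix a unit vector $a\in\R^N$. By the Brascamp-Lieb-Luttinger rearrangement inequality \cite{BLL}, $\mathbb P(|\sum a_iX_i|\leq t)$ does not decrease when $U$ is replaced by the centered ball of the same measure, whose radius is at least $n^{-1/n}$. By Stirling's formula, the uniform density on $B$ is at most $C\sqrt n$ times the density of $G/\sqrt n$, where $G$ is a standard Gaussian vector. Consequently,
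\begin{align*}
\mathbb P\Big(\Big|\sum a_iX_i\Big|\leq n^{-1/n}(1-n^{-1/5})\Big)&\leq(C\sqrt n)^N\,\mathbb P\big(|G|\leq(1-n^{-1/5})\sqrt n\big)\\
&\leq(C\sqrt n)^Ne^{-n^{3/5}}.
\end{align*}
Apply this to an $n^{-2}$-net of $S^{N-1}$ with at most $(3n^2)^N$ points, and recall that $|X_i|\leq n$. With probability tending to one, the Gram matrix $(X_i\cdot X_j)$ is at least $s^2$ times the identity, where $s=n^{-1/n}(1-n^{-1/5})-n^{-3/4}\to1$.

Take $G$ independent of the $X_i$, and condition on points $X_i$ with this property. The Gram matrix is the covariance of $(X_i\cdot G)_i$. So, on an enlarged probability space, $X_i\cdot G=z_i+s\zeta_i$, where the $\zeta_i$ are independent standard Gaussians, independent of $(z_i)$.

For any $N$ independent real random variables, the expected uniform distance between their empirical distribution function and its mean is at most $C/\sqrt N$, by symmetrization and Doob's inequality. We apply this twice to the variables $X_i\cdot G$, first conditionally on $G$, and then conditionally on $(X_i)$ and $(z_i)$. It follows that the distribution function of $X_1\cdot G$ given $G$ is, in expectation, within $o(1)$ of $\frac1N\sum\Phi((\cdot-z_i)/s)$. Finally write $G=|G|\theta$, and use that $|G|/\sqrt n\to1$ in probability and $s\to1$.
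\end{proof}

\begin{proposition}\label{glob}
Let $\Omega=\Omega_n\subset\R^n$ be open sets with $\mu(\Omega)=1$, where $n\to\infty$ along some sequence.
\begin{enumerate}
\item For $\theta$ in a set of measure $1-o(1)$, we have $f_\theta\leq\cI(F_\theta)+o(1)$ on $\R$.
\item Let $\kappa>0$. Suppose that, for $\theta$ in a set of measure $1-o(1)$, there is $y=y(\theta)$ with $f_\theta(y)\geq\kappa$ and $f_\theta(y)\geq\cI(F_\theta(y))-o(1)$. Then, for large $n$, the sets $\Omega_n$ have centered translates with $D\to0$.
\end{enumerate}
All the terms $o(1)$ are uniform in $\theta$ and $y$.
\end{proposition}

\begin{proof}
Remove from $\Omega$, one at a time and for as long as possible, subsets of measure at least $1/n$ that lie in a ball of radius $n$. Let $U$ be their union and $U_0=\Omega\setminus U$. Every ball of radius $n$ meets $U_0$ in measure less than $1/n$, so (\ref{riesz}) gives $\int_{U_0}|x-x'|^{-1}d\mu(x')\leq C/n$. By Lemma \ref{smooth} and the inequality $\|f\|_\infty^2\leq\|f\|_2\|f'\|_2$, we get $\int\|f_{U_0,\theta}\|_\infty^2\,d\sigma\to0$.

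By Lemma \ref{mix} and the convexity of $\mathcal M$, for $\theta$ in a set of measure $1-o(1)$ there is a measure $\pi$ of mass $\mu(U)$ such that $u=F_{U,\theta}-\Phi*\pi$ is uniformly $o(1)$. We have
\[
\|u'\|_\infty\leq2\|u\|_\infty/t+\sqrt t\,\|u''\|_2,\qquad t>0,
\]
and $\|u''\|_2\leq\|f_{U,\theta}'\|_2+\|\varphi'\|_2$ is bounded in probability by Lemma \ref{smooth}. After discarding a further set of directions of measure $o(1)$, we conclude that
\[
\|F_{U,\theta}-\Phi*\pi\|_\infty+\|f_\theta-\varphi*\pi\|_\infty=o(1).
\]
Fix such a $\theta$ and a point $y$. Let $S$ be a random variable in $[0,1]$ whose law is the image of $\pi$ under $z\mapsto\Phi(y-z)$, plus an atom of mass $F_{U_0,\theta}(y)$ at $1$, plus the remaining mass at $0$. Then $\E S=F_\theta(y)+o(1)$ and $\E\,\cI(S)=f_\theta(y)+o(1)$. Since $\cI''\leq-2$,
\begin{equation}
f_\theta(y)\leq\cI(F_\theta(y))-\operatorname{Var}S+o(1). \label{jensen}
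\end{equation}
This proves (1).

Under the hypothesis of (2), inequality (\ref{jensen}) at $y(\theta)$ shows that $\operatorname{Var}S\to0$, while $\E S$ stays in a compact subset of $(0,1)$. Hence $\mu(U_0)\to0$, and all but $o(1)$ of the mass of $\pi$ lies within $o(1)$ of one point. So, for $\theta$ in a set of measure $1-o(1)$, $F_\theta$ is uniformly close to a translate of $\Phi$.

Let $X,X'$ be independent and uniform in $\Omega$. With $\theta$ random, $\sqrt n\,(X-X')\cdot\theta$ converges in law to $N(0,2)$, and then so does $(X-X')\cdot G$. Therefore $\E\,e^{-t^2|X-X'|^2/2}\to e^{-t^2}$ for every $t$, which means that $|X-X'|^2\to2$ in probability.

Let $X_1,\dots,X_N$ be further independent copies of $X$, with arithmetic mean $\bar X$. For fixed $N$,
\[
|X-\bar X|^2=\frac1N\sum_i|X-X_i|^2-\frac1{2N^2}\sum_{i,j}|X_i-X_j|^2\to1+\frac1N
\]
in probability. Let $N\to\infty$ slowly, and take a suitable value of $\bar X$ as the origin. Then $|X|\to1$, and so $X\cdot X'\to0$, in probability. Put $\widetilde X=X\chi_{\{|X|\leq2\}}$. For all unit vectors $e$,
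\[
\big(\E(\widetilde X\cdot e)^2\big)^2\leq\|\E\,\widetilde X\otimes\widetilde X\|_{HS}^2=\E(\widetilde X\cdot\widetilde X')^2\to0.
\]
The function $\Gamma(x)=\E(|X-x|-|X|)$ is convex and $C^1$, and $\Gamma(0)=0$. For each $t>0$ it tends to $\sqrt{1+t^2}-1>0$, uniformly on $|x|=t$. Hence $\Gamma$ has a minimum at a point $x_n$ with $|x_n|\to0$. The equation $\nabla\Gamma(x_n)=0$ says that $\Omega-x_n$ is centered. For this translate,
\[
D\leq\int_B(1-r)\,d\mu+\E\,\delta(|X-x_n|)\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Both statements are invariant under translations. By Propositions \ref{loc1} and \ref{loc2}, together with (\ref{gauss}), (\ref{lsc}) and (\ref{asym}), they hold with some constant $c$ for large $n$ and all centered sets with $D\leq D_0$. Suppose that one of them fails with this $c$ in arbitrarily high dimensions. It suffices to check the hypothesis of Proposition \ref{glob}(2) for the counterexamples, since its conclusion is then a contradiction.

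In the case of Theorem \ref{thm1}, (\ref{lsc}) and (\ref{gauss}) give $\int\max f_\theta\,d\sigma\geq\varphi(0)-o(1)$. The function $\max f_\theta$ is bounded in $L^2(\sigma)$ by Lemma \ref{smooth}. By Proposition \ref{glob}(1) it is at most $\varphi(0)+o(1)$ outside a set of measure $o(1)$. Thus $\max f_\theta\to\varphi(0)=\max\cI$ in measure, and we take for $y(\theta)$ a maximum point of $f_\theta$.

In the case of Theorem \ref{thm2}, let $v_n$ be a volume at which the inequality fails, and choose $y(\theta)$ with $F_\theta(y)=v_n$. By (\ref{lsc}) and (\ref{gauss}), for almost every $\theta$,
\[
f_\theta(y)\geq n^{-1/2}I_\Omega(v_n)\geq(1-4c/n)\,\cI(v_n).
\]
Since $\cI(v_n)\geq\cI(\varepsilon)>0$, the hypothesis holds again.
\end{proof}

\section{Applications\label{appl}}

\subsection{Sobolev-Poincar\'e inequalities}

Let $Y$ be a rearrangement invariant space on $(0,1)$, with fundamental function $\phi_Y(v)=\|\chi_{(0,v)}\|_Y$. Let $C_Y(\Omega)\in(0,\infty]$ be the best constant in
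\[
\|f-\operatorname{med}(f)\|_{Y(\Omega,\mu)}\leq C_Y(\Omega)\,\omega_n^{-1}|Df|(\Omega),\qquad f\in BV(\Omega),
\]
where $\operatorname{med}(f)$ is any median of $f$. The coarea formula and Minkowski's inequality reduce this inequality to characteristic functions, so that
\begin{equation}
C_Y(\Omega)=\sup_{0<v\leq1/2}\frac{\phi_Y(v)}{I_\Omega(v)}. \label{best}
\end{equation}

\begin{corollary}
Let $n\geq n_0$ and $1\leq q\leq\frac n{n-1}$. For every open $\Omega$ with $|\Omega|=|B|$,
\[
C_{L^q}(\Omega)\geq C_{L^q}(B)\Big(1+\frac cn\,\cA(\Omega)^2\Big).
\]
In particular, the ball has the largest Cheeger constant $1/C_{L^1}$.
\end{corollary}

\begin{proof}
By (\ref{mazya}), for the ball the supremum in (\ref{best}) is attained at $v=\frac12$. Apply Theorem \ref{thm1}.
\end{proof}

For convex sets we can allow any target whose gain of integrability is smaller than the Gaussian one.

\begin{corollary}
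Suppose that $\phi_Y(v)=o\big(v(\log\frac1v)^{1/2}\big)$ as $v\to0$. For $n\geq n_0(Y)$, balls are the only minimizers of $C_Y$ among open convex sets with $|\Omega|=|B|$.
\end{corollary}

\begin{proof}
We have $\cI(v)\sim v(2\log\frac1v)^{1/2}$ as $v\to0$. By (\ref{gauss}), for the ball the supremum in (\ref{best}) can therefore be restricted to $v\geq\varepsilon$, with $\varepsilon=\varepsilon(Y)$ independent of $n$. Apply Theorem \ref{thm2}.
\end{proof}

\subsection{The integral transference condition}

The inequalities of \cite{MM} in small Lebesgue spaces rest on a dimension free bound for $\int\frac{dv}{J(v)(\log\frac1v)^{1/2}}$, where $J$ is an isoperimetric estimator. On domains of volume one, this bound is verified there for the profile of $\R^n$, which governs functions vanishing on the boundary. For the relative profile, no choice of domains can achieve it.

\begin{corollary}
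Let $\Omega_n\subset\R^n$ be open sets of Lebesgue measure one, and let $J_n\geq0$ be continuous minorants of their isoperimetric profiles with respect to Lebesgue measure. Then $\limsup_nJ_n(v)\leq\sqrt{2\pi e}\,\cI(v)$ for every $v\in(0,1)$, and
\[
\lim_{n\to\infty}\int_0^{1/2}\frac{dv}{J_n(v)(\log\frac1v)^{1/2}}=\infty.
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{glob}(1) and (\ref{lsc}) to $\omega_n^{1/n}\Omega_n$, and use $\sqrt n\,\omega_n^{1/n}\to\sqrt{2\pi e}$. The second assertion follows from Fatou's lemma, because the integral diverges when $J_n$ is replaced by $\cI$.
\end{proof}

\subsection{The Radon transform}

Finally, we obtain the sharp constant in a Lorentz space estimate of Oberlin-Stein type.

\begin{corollary}
For $n\geq n_0$ and $f\in C_c(\R^n)$,
\[
\int_{S^{n-1}}\sup_t\Big|\int_{\{x\cdot\theta=t\}}f\,d\cH^{n-1}\Big|\,d\sigma(\theta)\leq\omega_{n-1}\int_0^\infty\mu\{|f|>s\}^{1-1/n}\,ds,
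\]
with equality when $f$ is nonnegative, radial and nonincreasing.
\end{corollary}

\begin{proof}
Write $|f|=\int_0^\infty\chi_{\{|f|>s\}}\,ds$ and apply Theorem \ref{thm1}, after scaling, to each open set $\{|f|>s\}$. In the radial case these sets are concentric balls, and all the suprema are attained at $t=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL}D. Bakry and M. Ledoux, \textsl{L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. \textbf{123} (1996), 259-281.

\bibitem{Be}W. Beckner, \textsl{Sharp Sobolev inequalities on the sphere and the Moser-Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213-242.

\bibitem{Berry}J. Berry et al., \textsl{The convex body isoperimetric conjecture}, Rose-Hulman Undergrad. Math. J. \textbf{18} (2017).

\bibitem{BKL}P. Bizeul, B. Klartag and J. Lehec, \textsl{Presenting a proof of the Kannan-Lov\'asz-Simonovits conjecture}, arXiv:2610.05474.

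\bibitem{BoS}J. Bokowski and E. Sperner, \textsl{Zerlegung konvexer K\"orper durch minimale Trennfl\"achen}, J. Reine Angew. Math. \textbf{311/312} (1979), 80-100.

\bibitem{BLL}H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \textsl{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. \textbf{17} (1974), 227-237.

\bibitem{CFG}H. T. Croft, K. J. Falconer and R. K. Guy, \textsl{Unsolved Problems in Geometry}, Springer, New York, 1991.

\bibitem{DF}P. Diaconis and D. Freedman, \textsl{Asymptotics of graphical projection pursuit}, Ann. Statist. \textbf{12} (1984), 793-815.

\bibitem{EFKNT}L. Esposito, V. Ferone, B. Kawohl, C. Nitsch and C. Trombetti, \textsl{The longest shortest fence and sharp Poincar\'e-Sobolev inequalities}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 821-851.

\bibitem{Fal}K. J. Falconer, \textsl{Continuity properties of $k$-plane integrals and Besicovitch sets}, Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980), 221-226.

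\bibitem{Gu}L. Guth, \textsl{The width-volume inequality}, Geom. Funct. Anal. \textbf{17} (2007), 1139-1179.

\bibitem{KR}B. Klartag and O. Regev, \textsl{Quantum one-way communication can be exponentially stronger than classical communication}, Proc. 43rd ACM STOC (2011), 31-40.

\bibitem{MM}J. Mart\'in and M. Milman, \textsl{Integral isoperimetric transference and dimensionless Sobolev inequalities}, arXiv preprint, 2013.

\bibitem{Maz}V. G. Maz'ya, \textsl{Sobolev Spaces}, Springer, New York, 1985.

\bibitem{OS}D. M. Oberlin and E. M. Stein, \textsl{Mapping properties of the Radon transform}, Indiana Univ. Math. J. \textbf{31} (1982), 641-650.

\bibitem{OAI}OpenAI, \textsl{A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures}, preprint, 2026, github.com/openai/math.

\bibitem{Pol}G. P\'olya, \textsl{Aufgabe 283}, Elem. Math. \textbf{13} (1958), 40-41.

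\bibitem{Ros}A. Ros, \textsl{The isoperimetric problem}, in Global Theory of Minimal Surfaces, Clay Math. Proc. \textbf{2}, Amer. Math. Soc., 2005, 175-209.

\bibitem{WW}B.-H. Wang and Y.-K. Wang, \textsl{A note on the convex body isoperimetric conjecture in the plane}, Illinois J. Math. \textbf{66} (2022).

\bibitem{Wei}H. F. Weinberger, \textsl{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. \textbf{5} (1956), 633-636.

\end{thebibliography}
\end{document}
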